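\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{straight}{Straightening Lemma}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\un}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}

\begin{document}

\title[Bruno's condition in several variables]{Decorated planar trees and\\ Bruno's condition in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bruno's arithmetical condition ensures that every holomorphic germ of $(\CC^d,0)$ with a given diagonal linear part can be linearised. It is necessary for $d=1$, by a theorem of Yoccoz. We show that it is not necessary for any $d\ge 2$. The conjugacy is expanded over decorated planar rooted trees, whose decorations record the direction of each small divisor. This leads to a strictly weaker sufficient condition, expressed by successive truncations of a convex set. For multipliers of modulus one we prove a necessary condition of the same form. For germs preserving the coordinate hyperplanes we obtain an exact criterion whenever the strong near-resonances of each scale are collinear, for instance when $d-1$ of the multipliers form a Diophantine vector.
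\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Lambda$ be an invertible diagonal matrix with entries $\lambda=(\lambda_1,\ldots,\lambda_d)$, and let $F(z)=\Lambda z+f(z)$ be a holomorphic germ with $f(z)=O(z^2)$. Our subject is the conjugacy equation
\begin{equation}\label{conj}
H(\Lambda z)=F\big(H(z)\big),\qquad H(z)=z+O(z^2).
\end{equation}
Write $\NN=\{0,1,\ldots\}$, let $|k|$ be the sum of the entries of $k\in\ZZ^d$, and put
\[
\Gamma:=\{\alpha-e_j:\ \alpha\in\NN^d,\ |\alpha|\ge2,\ 1\le j\le d\},\qquad b(k):=-\log|\lambda^k-1|.
\]
We assume throughout that $\lambda$ is \textsl{non-resonant}, i.e., $\lambda^k\neq1$ for $k\in\Gamma$. Equation \eqref{conj} then has a unique formal solution. We call $\lambda$ \textsl{linearising} if this solution converges for every $F$, and \textsl{weakly linearising} if it converges for every $F$ which preserves each coordinate hyperplane.

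\medskip

After the work of C.~L.~Siegel \cite{S42}, A.~D.~Bruno \cite{B71} found the sufficient condition which bears his name. See \cite{P86,A10} for maps in several variables. With $q(t):=\min\{|k|:\ k\in\Gamma,\ b(k)\ge t\}$ and $\min\emptyset=+\infty$, it reads\footnote{The usual form is $\sum_m2^{-m}\max\big(0,\max_{|k|\le 2^m}b(k)\big)<+\infty$. Each of the two series converges if and only if $\int_1^{+\infty}dt/q(t)$ does.}
\begin{equation}\tag{B}\label{B}
\sum_{n\ge1}\frac{2^n}{q(2^n)}<+\infty.
\end{equation}
J.-C.~Yoccoz \cite{Y95} proved that \eqref{B} is necessary for $d=1$. Whether it is necessary for $d\ge2$ is a long-standing question, recorded for example in the survey \cite{A10} by M.~Abate. To our knowledge, the necessary conditions available in several variables are Cremer's, namely that $b(k)/|k|$ be bounded above, and those obtained by reduction to one variable. The closest work we know of is by F.~Argentieri and L.~Corsi \cite{AC25}, who run a KAM scheme for diffeomorphisms of tori under a weakened Bruno condition. We have not compared their condition with ours.

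\medskip

We first answer the question in the negative for every $d\ge2$ (Theorem \ref{example}). Condition \eqref{B} adds up the losses caused by small divisors of different scales, regardless of the directions of the vectors $k$. These losses only add up fully when the directions are close. We therefore replace Bruno's series by a sequence of truncations of a convex set, and obtain a weaker sufficient condition (Theorem \ref{sufficient}). The method resembles that of the paper \cite{CEMM} on planarly branched rough paths. There the solution of a differential equation is expanded over decorated planar forests, and each term is split into a scalar coefficient and a factor governed by Cauchy estimates. The coefficient is bounded recursively by cutting the forest into pieces, and the exponential count of planar forests does the rest. Our expansion has a similar form, with a product of small divisors as the coefficient. Tree expansions for \eqref{conj} are themselves classical, notably through J.~Ecalle's arborification \cite{E92,FMS18}, and the decomposition into blocks used below refines the counting lemmas of Siegel and Bruno.

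\medskip

We then show that the truncations describe a real obstruction. For multipliers of modulus one, they give a necessary condition along any lacunary sequence of near-resonances (Theorem \ref{necessary}). The proof adapts to several variables the gluing idea behind Yoccoz's inverse renormalisation. When the strong near-resonances of each scale are collinear, this characterises the weakly linearising multipliers (Theorem \ref{criterion}). We do not obtain a characterisation for arbitrary $\lambda$. The remaining gaps are listed in Remark \ref{gaps}.

\medskip

Section \ref{sec:formal} sets up the tree expansion, and Section \ref{sec:trunc} introduces the arithmetical condition. Section \ref{sec:conv} contains the convergence theorem and the counterexample. The gluing construction is carried out in Section \ref{sec:glue} and applied in Section \ref{sec:nec}. The analytic lemma on which it rests is proved in the Appendix.

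\section{Formal series expansion of the conjugacy}\label{sec:formal}

We split $\Gamma$ into $\Gamma_+:=\NN^d\setminus\{0\}$ and the set $\Gamma_-$ of its elements which have an entry $-1$. Write
\[
f_j(z)=\sum_{r\ge2}\ \sum_{1\le j_1,\ldots,j_r\le d}f_{j;j_1\cdots j_r}\,z_{j_1}\cdots z_{j_r}
\]
with coefficients symmetric in $j_1,\ldots,j_r$. By the Cauchy estimates there is $M\ge1$ such that $|\lambda_j^{-1}f_{j;j_1\cdots j_r}|\le M^r$.

Let $\mathcal T$ be the set of planar rooted trees in which each vertex $v$ carries a decoration $j(v)\in\{1,\ldots,d\}$, and no vertex has exactly one child. Trees grow upwards from the root. For $\tau\in\mathcal T$, let $V(\tau)$ be the set of its inner vertices, i.e., those which are not leaves, and let $\alpha(\tau)\in\NN^d$ count the decorations of its leaves. For $v\in V(\tau)$ with children $c_1,\ldots,c_r$, let $\tau_v$ be the subtree rooted at $v$, and define two elements of $\Gamma$ by
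\[
w(v):=e_{j(c_1)}+\cdots+e_{j(c_r)}-e_{j(v)},\qquad k(v):=\alpha(\tau_v)-e_{j(v)}=\sum_{v'\in V(\tau_v)}w(v').
\]
The tree is \textsl{positive} if $w(v)\in\Gamma_+$ for all $v\in V(\tau)$. Finally, set
\[
S(\tau):=\prod_{v\in V(\tau)}\frac1{\lambda^{k(v)}-1},\qquad f_\tau:=\prod_{v\in V(\tau)}\lambda_{j(v)}^{-1}f_{j(v);j(c_1)\cdots j(c_r)}.
\]

\begin{proposition}\label{trees}
Suppose that $|S(\tau)|\le C^N$ for every $N$ and every tree $\tau\in\mathcal T$ with $N$ leaves. Then $\lambda$ is linearising. If the bound holds for positive trees, then $\lambda$ is weakly linearising.
\end{proposition}

\begin{proof}
The coefficient of $z^\alpha$ in $H_j$, multiplied by $\lambda^\alpha-\lambda_j$, is the coefficient of $z^\alpha$ in $f_j(H)$. Removing the root of a tree leaves an ordered list of trees. Hence, by induction on the degree,
\[
H_j(z)=\sum_{\tau}S(\tau)f_\tau\,z^{\alpha(\tau)},
\]
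where $\tau$ runs over the trees whose root is decorated by $j$. A tree with $N$ leaves has fewer than $2N$ vertices. So $|f_\tau|\le M^{2N}$, and there are at most $(4d)^{2N}$ such trees. If $F$ preserves the coordinate hyperplanes, then $z_j$ divides $f_j$, and $f_\tau$ vanishes unless $\tau$ is positive.
\end{proof}

\section{Truncations of convex regions}\label{sec:trunc}

The convex sets below are logarithmic images of Reinhardt domains. Each near-resonance will remove a cap from such a set.

\subsection{Summable sequences of truncations}

A \textsl{region} is a non-empty closed convex subset $\Omega$ of $]-\infty,0]^d$ which is stable under decreasing any coordinate. Put $\un:=(1,\ldots,1)$ and $h_\Omega(k):=\sup_{x\in\Omega}\langle k,x\rangle$ for $k\in\NN^d$. For a finite set $E\subset\Gamma_+$ and a \textsl{depth} $b\ge0$, the \textsl{truncation} of $\Omega$ is the region
\[
\Omega[E,b]:=\{x\in\Omega:\ \langle k,x\rangle\le h_\Omega(k)-b\ \text{ for all }k\in E\}.
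\]
It increases with $\Omega$, decreases with $E$ and $b$, and commutes with translations. For single vectors we have
\begin{equation}\label{rules}
\Omega[k,b][k,b']=\Omega[k,b+b'],\qquad \Omega[k,b]\subset\Omega[tk,b]\quad(t\ge1).
\end{equation}
A region is \textsl{$M$-cylindrical} if it is stable under replacing any coordinate $x_j$ by $\max(x_j,-M)$.

\begin{definition}
Given a sequence $(E_n,b_n)_{n\ge1}$, set $\Omega_0:=\,]-\infty,0]^d$ and $\Omega_n:=\Omega_{n-1}[E_n,b_n]$. The sequence is {\rm summable} if there is $R$ such that $-R\un\in\Omega_n$ for all $n$.
\end{definition}

\begin{lemma}\label{basic}\
\begin{enumerate}
\item If $\sum_nb_n/\min_{k\in E_n}|k|<+\infty$, the sequence is summable.
\item Multiplying all depths by a positive constant does not affect summability.
\item A sequence which splits into finitely many summable subsequences is summable. In particular, finitely many terms may always be discarded.
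\item The region $\Omega_n$ is $(b_1+\cdots+b_n)$-cylindrical.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item holds because $\Omega_n$ contains $\Omega_{n-1}-(b_n/\min_{E_n}|k|)\un$. The second follows by homothety.

For the third, take two complementary subsequences, padded with empty sets, and let $\Omega'_n,\Omega''_n$ be their regions. We claim that $\Omega'_n+\Omega''_n\subset\Omega_n$. Assume this for $n-1$, and let $n$ belong to the first subsequence, say. For $x'\in\Omega'_n$, $x''\in\Omega''_n$ and $k\in E_n$ we get
\[
\langle k,x'+x''\rangle\le h_{\Omega'_{n-1}}(k)-b_n+h_{\Omega''_{n-1}}(k)\le h_{\Omega_{n-1}}(k)-b_n,
\]
which proves the claim.

For the last item, put $M_n=b_1+\cdots+b_n$ and let $x\in\Omega_n$ with $x_j<-M_n$. By induction, the point $x'$ obtained by raising $x_j$ to $-M_{n-1}$ lies in $\Omega_{n-1}$. Then $x'-b_ne_j$ satisfies the new constraints with $k_j\ge1$. It satisfies those with $k_j=0$ because $x$ does.
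\end{proof}

In dimension two, summability is explicit when the slopes are monotone.

\begin{proposition}\label{slopes}
Let $k_n=(m_n,l_n)\in\NN^2$, with $l_n\ge1$ and $m_n/l_n$ non-decreasing. Then $(k_n,b_n)$ is summable if and only if
\begin{equation}\label{explicit}
\sup_n\ \frac{l_n}{|k_n|}\sum_{i\le n}\frac{b_i}{l_i}<+\infty.
\end{equation}
\end{proposition}

\begin{proof}
Put $s_n=\sum_{i\le n}b_i/l_i$. We show by induction that $\Omega_n$ is defined in $\Omega_0$ by the inequalities $\langle k_i,x\rangle\le-l_is_i$ for $i\le n$. This region contains $(0,-s_n)$, and $k_{n+1}/l_{n+1}-k_n/l_n$ is a non-negative multiple of $e_1$. Hence $h_{\Omega_n}(k_{n+1})=-l_{n+1}s_n$, which gives the induction step. It remains to test the points $-R\un$.
\end{proof}

For a constant slope, \eqref{explicit} is the convergence of $\sum b_n/|k_n|$. For $l_n=1$ and geometrically growing depths, it only asks that $b_n/|k_n|$ be bounded.

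\subsection{The arithmetical condition}

From now on, $E_n$ denotes the set of \textsl{strong near-resonances of scale $n$}:
\[
E_n:=\{k\in\Gamma_+:\ |k|\le4^n,\ b(k)\ge2^n\}.
\]
We also put $q_-(t):=\min\{|k|:\ k\in\Gamma_-,\ b(k)\ge t\}$, and consider two conditions:
\begin{gather}
\text{the sequence }(E_n,2^n)_{n\ge1}\text{ is summable},\tag{C}\label{C}\\
\beta:=\sum_{n\ge1}\frac{2^n}{q_-(2^n)}<+\infty.\tag{B$_-$}\label{Bm}
\end{gather}
Bruno's condition implies both, by Lemma \ref{basic}(1). For $d=1$ the set $\Gamma_-$ is empty, and \eqref{C} is equivalent to \eqref{B}.

\section{Convergence of the tree expansion}\label{sec:conv}

We bound $S(\tau)$ by cutting $\tau$ at its small divisors, one scale at a time.

\subsection{Blocks}

Fix a tree $\tau$ with $N$ leaves. For $n\ge3$, let $V_n$ be the set of inner vertices $v$ with $b(k(v))\ge2^{n+1}$. In the graph induced on $V(\tau)$, remove the edge joining each $v\in V_n$ to its parent. The connected components are the \textsl{$n$-blocks}. Each $(n+1)$-block is a union of $n$-blocks. The lowest vertex of an $n$-block lies in $V_n$, except possibly for the block of the root.

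The \textsl{weight} of a block $B$ is $w(B):=\sum_{v\in B}w(v)$. The vertices of $B$ together with their children form a tree of $\mathcal T$ with $|w(B)|+1$ leaves, so $w(B)\in\Gamma$. The numbers $|w(B)|$ of all $n$-blocks add up to $N-1$. An $n$-block is \textsl{resonant} if its lowest vertex lies in $V_n$ and $w(B)\in E_n$. Otherwise it is \textsl{ordinary}.

\begin{lemma}\label{blocks}
Let $B$ be an ordinary $n$-block whose lowest vertex lies in $V_n$. Then either $|w(B)|>4^n$, or $w(B)\in\Gamma_-$ and $|w(B)|\ge q_-(2^n)$.
\end{lemma}

\begin{proof}
Let $v$ be the lowest vertex, and suppose $|w(B)|\le4^n$. We have $w(B)=k(v)-\sum_ik(v_i)$, where the $v_i\in V_n$ are the inner vertices attached just above $B$. There are at most $4^n+1$ of them. Each of the numbers $\lambda^{k(v)},\lambda^{k(v_i)}$ has a logarithm of modulus at most $2e^{-2^{n+1}}$. Since $n\ge3$,
\[
|\lambda^{w(B)}-1|\le4(4^n+2)e^{-2^{n+1}}\le e^{-2^n}.
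\]
As $w(B)\notin E_n$, the second alternative holds.
\end{proof}

\subsection{The sufficient condition}

\begin{theorem}\label{sufficient}
If \eqref{C} holds, then $\lambda$ is weakly linearising. If \eqref{C} and \eqref{Bm} hold, then $\lambda$ is linearising.
\end{theorem}

\begin{proof}
Blocks of positive trees have weights in $\Gamma_+$. For the first assertion we may therefore read $q_-=+\infty$ and $\beta=0$ below.

Let $\Omega_n$ be the regions of the sequence $(E_n,2^n)$, all containing $-R\un$, and put $\phi_n:=-h_{\Omega_n}$ on $\NN^d$. These functions are non-negative and superadditive, hence monotone, and they increase with $n$. Moreover
\begin{equation}\label{phi}
\phi_n(w)\le R|w|,\qquad \phi_n(w+e_j)\le\phi_n(w)+2^{n+1},\qquad \phi_n(w)\ge\phi_{n-1}(w)+2^n\ \text{ if }w\in E_n.
\end{equation}
The middle inequality comes from Lemma \ref{basic}(4).

For an $n$-block $B$, let $r_i(B)$ and $o_i(B)$ be the numbers of resonant and ordinary $i$-blocks contained in $B$. Let $w^+$ denote the positive part of $w$. We claim that
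\begin{equation}\label{claim}
\sum_{i=3}^n2^ir_i(B)\le\phi_n\big(w(B)^+\big)+\sum_{i=3}^{n-1}2^{i+1}o_i(B).
\end{equation}
For $n=3$ this follows from \eqref{phi}. For $n>3$, split $B$ into $(n-1)$-blocks $B_s$. Each $B_s$ with weight in $\Gamma_-$ is ordinary, and has $w(B_s)^+=w(B_s)+e_j$ for some $j$. So $\sum_sw(B_s)^+$ is bounded by $w(B)^+$ plus at most $o_{n-1}(B)$ basis vectors, and
\[
\sum_s\phi_{n-1}\big(w(B_s)^+\big)\le\phi_{n-1}\big(w(B)^+\big)+2^no_{n-1}(B).
\]
Add up the inequalities \eqref{claim} for the $B_s$. If $B$ is resonant, the extra term $2^n$ on the left is absorbed by the last inequality of \eqref{phi}. This proves the claim.

Let $r_n,o_n$ be the total numbers of resonant and ordinary $n$-blocks. Suppose that $V_3\ne\emptyset$, and let $m$ be the largest index with $V_m\neq\emptyset$. An $m$-block with lowest vertex in $V_m$ is either resonant, so that $2^m\le RN$ by \eqref{phi}, or subject to Lemma \ref{blocks}. In all cases $2^m\le\max(R,1,\beta)N$. The same lemma gives $o_n\le1+N\big(4^{-n}+q_-(2^n)^{-1}\big)$, whence
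\[
P:=\sum_{n=3}^m2^{n+1}o_n\le2^{m+2}+2(1+\beta)N\le C_1N,
\]
with $C_1$ independent of $\tau$. The only $(m+1)$-block is $V(\tau)$, so \eqref{claim} yields $\sum_n2^nr_n\le RN+P$. Finally, each inner vertex satisfies $b(k(v))\le16+\sum_{n:\,v\in V_n}2^{n+1}$, and $\#V_n\le r_n+o_n$. Therefore
\[
\log|S(\tau)|\le16N+2RN+3C_1N,
\]
and this also holds when $V_3=\emptyset$. We conclude by Proposition \ref{trees}.
\end{proof}

\subsection{A linearising multiplier outside Bruno's class}

\begin{theorem}\label{example}
For every $d\ge2$ there is a non-resonant $\lambda$, with all $|\lambda_j|=1$, which is linearising and does not satisfy \eqref{B}.
\end{theorem}

\begin{proof}
Let first $d=2$, and take $\lambda_1=e^{2\pi i\theta}$ with $\theta=(\sqrt5-1)/2$. There are constants $c_1,c_2>0$ such that $|\lambda_1^m-1|\ge c_1/|m|$ for all integers $m\neq0$, and $|\lambda_1^m-1|\le c_2/m$ when $m$ is a Fibonacci number. Set $a_1=1$, and let $a_{i+1}-a_i$ be the least Fibonacci number not smaller than $e^{a_i}$. Thus $e^{a_i}\le a_{i+1}-a_i\le2e^{a_i}$. Define
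\[
\lambda_2:=\lim_{i\to+\infty}\lambda_1^{-a_i},\qquad\delta_i:=|\lambda_1^{a_i}\lambda_2-1|.
\]
Since $\lambda_1^{a_i}\lambda_2=\prod_{s\ge i}\lambda_1^{a_s-a_{s+1}}$, the ratio $\delta_i/e^{-a_i}$ stays between two positive constants for large $i$. Consequently $q(t)\le a_i+1$ for $t\le a_i/2$. The integral $\int_1^{+\infty}dt/q(t)$ diverges, and \eqref{B} fails.

Now let $k=(m,l)\in\ZZ^2$ with $K:=|m|+|l|$ large, and let $i$ be the least index with $K\le e^{a_i/3}$. Then $a_i\le3e^{a_{i-1}}\le3K^3$. We use $\lambda^k=\lambda_1^{m-la_i}(\lambda_1^{a_i}\lambda_2)^l$.
\begin{itemize}
\item If $m\neq la_i$, then $|\lambda^k-1|\ge c_1/(Ka_i)-K\delta_i\ge c_1/(6K^4)$, because $K^2a_i\delta_i$ is small.
\item If $k=l(a_i,1)$, then $|\lambda^k-1|\ge\delta_i$, because $|l|\delta_i$ is small.
\end{itemize}
In particular $\lambda^k\ne1$ for large $K$, and hence for every $k\ne0$, by taking multiples. Large elements of $\Gamma_-$ fall under the first case, so \eqref{Bm} holds.

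For large $n$, every element of $E_n$ falls under the second case, with $2^{n-1}\le a_i\le4^n$. There is at most one such index $i$, and it does not decrease with $n$. By \eqref{rules} it is enough to truncate by the vector $(a_i,1)$ at depth $2^n$. The quantity in \eqref{explicit} is then at most $2^{n+1}/a_i\le4$. So \eqref{C} holds, and $\lambda$ is linearising by Theorem \ref{sufficient}.

For $d>2$, the Borel--Cantelli lemma provides $\lambda_3,\ldots,\lambda_d$ of modulus one and $c>0$ such that $|\lambda^k-1|\ge c(\sum_j|k_j|)^{-d-1}$ whenever $(k_3,\ldots,k_d)\ne0$. Then \eqref{Bm} still holds, and the sets $E_n$ are unchanged for large $n$.
\end{proof}

\section{Extending a germ across a truncation}\label{sec:glue}

In this section and the next, $|\lambda_j|=1$ for all $j$. We show that a map very close to $\Lambda$ on a truncated domain is conjugate, near the origin, to a map close to $\Lambda$ on almost the whole domain.

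\subsection{Domains, maps and a covering space}\label{cover}

We denote by $\|\cdot\|$ the maximum norm of $\CC^d$. Products and exponentials of vectors are taken componentwise. For a region $\Omega$, put
\[
\cD(\Omega):=\{z\in\CC^d:\ \text{there is }x\in\Omega\text{ with }|z_j|<e^{x_j}\text{ for all }j\}.
\]
Let $\cF(\Omega,\eta)$ be the set of maps $z\mapsto\Lambda ze^{p(z)}$, where $p:\cD(\Omega)\to\CC^d$ is holomorphic and $\|p(z)\|\le\eta|z_1\cdots z_d|$. If $\Omega$ is $M$-cylindrical, each point of $\cD(\Omega)$ lies in a polydisc contained in $\cD(\Omega)$, centred at $0$, with radii at least $e^{-M}$. The Schwarz lemma then gives, for any holomorphic $p$ vanishing on the coordinate hyperplanes,
\begin{equation}\label{schwarz}
\|p(z)\|\le e^{dM}|z_1\cdots z_d|\,\sup\|p\|.
\end{equation}

Given $k\in\Gamma_+$, we use logarithmic coordinates $z=e^\zeta$ and choose an argument of $z^k$:
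\[
X:=\{(\zeta,\vartheta)\in(\CC/2\pi i\ZZ)^d\times\RR:\ \operatorname{Im}\langle k,\zeta\rangle\equiv\vartheta\bmod2\pi\}.
\]
This is a commutative complex Lie group, not necessarily connected, which covers $(\CC^*)^d$. Its deck group is generated by $\Delta:\vartheta\mapsto\vartheta+2\pi$. A vector $v\in\CC^d$ acts on $X$ by translation, changing $\vartheta$ by $\operatorname{Im}\langle k,v\rangle$. We denote points of $X$ simply by $\zeta$, and write
\[
x=\operatorname{Re}\zeta,\qquad\sigma=x_1+\cdots+x_d,\qquad X(\Omega,I):=\{x\in\operatorname{int}\Omega,\ \vartheta\in I\}.
\]

\begin{straight}
There are $c,C>0$, depending only on $d$, with the following property. Let $t\in X$ have real part zero and $\vartheta(t)=a\in\,]0,2\pi]$. Let $0<\delta\le a/2$, $0<\rho\le\min(1,\delta/(2|k|))$ and $s\in\{1/2,1\}$. Let $p:X(\Omega,]-\delta,\delta[)\to\CC^d$ be holomorphic, with $\|p\|\le\eta e^{s\sigma}$ and $\eta\le c\rho^{d+2}$. Then there is a holomorphic map $\chi=\id+g$ on $X(\Omega-\rho\un,]-\delta/2,a+\delta/2[)$ such that $\|g\|\le C\rho^{-d-1}\eta e^{s\sigma/2}$ and
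\[
\chi(\zeta+t)=\chi(\zeta)+t+p\big(\chi(\zeta)\big)\qquad\text{for }|\vartheta|<\delta/2.
\]
The same holds with $\vartheta$ replaced by $\pm\vartheta+\mathrm{const}$ in the definition of the strips, where now $a=\pm\vartheta(t)$.
\end{straight}

The proof is given in the Appendix.

\subsection{The gluing construction}

Put $A:=4d+12$. We consider a region $\Omega$ and a vector $k$ such that, with $b=b(k)$,
\begin{equation}\label{standing}
k_j\ge1\text{ for all }j,\qquad b\ge b_*,\qquad|k|\le b^2,\qquad\Omega\text{ is }\tfrac b{10d}\text{-cylindrical}.
\end{equation}
Here $b_*$ is a sufficiently large constant, and both $b_*$ and the constants $C$ below depend only on $d$. Set
\[
\Omega':=\Omega[k,b/2],\qquad r:=e^{-b/7},\qquad y:=e^{1+b/2-h_\Omega(k)}z^k.
\]
Then $|y|\le e^{1+b/2}$ over $\Omega$, and $\Omega'$ is the part of $\Omega$ where $|y|\le e$.

Write $\lambda^k=e^{i\kappa}$ with $e^{-b}\le|\kappa|\le2e^{-b}$. The map $\Lambda$ lifts to a translation $T$ of $X$ which fixes $x$ and adds $\kappa$ to $\vartheta$. A map $\Lambda ze^{p}$ lifts to $T+p$, and we keep the same name for the lift. Using principal logarithms, define
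\[
K:=\id-\log(1+y)\frac{\un}{|k|},\qquad F_0:=T-\log\big(1+(1-\lambda^k)y\big)\frac{\un}{|k|}.
\]
Both commute with $\Delta$. The map $K$ transforms $y$ into $y/(1+y)$. It is a bijection from $\{y\notin\,]-\infty,-1]\}$ onto $\{y\notin[1,+\infty[\}$, with inverse $\id-\log(1-y)\un/|k|$. A direct computation gives
\begin{equation}\label{model}
K\circ F_0=T\circ K
\end{equation}
over $\Omega$, wherever $\operatorname{Re}y>0$ or $|y|<1/2$. The map $F_0$ differs from $T$ by at most $Ce^{-b/2}/|k|$ over $\Omega$. By \eqref{schwarz}, it belongs to $\cF(\Omega,e^{-b/3})$.

\begin{proposition}\label{glue}
Assume \eqref{standing}, and let $\widetilde F\in\cF(\Omega',e^{-Ab})$. There are $F\in\cF(\Omega-r\un,e^{-b/3})$ and a map $\Psi(z)=ze^{g(z)}$ such that $\Psi\circ F=\widetilde F\circ\Psi$ near the origin. Here $g$ is holomorphic on $\cD(\Omega-r\un)\cap\{|y|<e^{-b/6}\}$, with $g(0)=0$ and $\|g\|\le1/2$.
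\end{proposition}

\begin{proof}
Put $\rho=e^{-2b}$. The maps $\chi$ and $\psi$ below differ from the identity by much less than $\rho$. By the Cauchy estimates and the contraction principle, they are locally injective and have inverses close to the identity at distance $2\rho$ or more from the boundary of their domains. These are the inverses we use.

\smallskip

\textsl{First step: linearising $\widetilde F$ on a sector.} Apply the Straightening Lemma to $\widetilde F$ over $\Omega'$, with $a=|\kappa|$, $\delta=a/2$ and $s=1$. Centre the strip at $\vartheta=-4\pi$ if $\kappa>0$, and at $\vartheta=4\pi$ otherwise. Then extend $\chi$ through the relation
\begin{equation}\label{chi}
\chi\circ T=\widetilde F\circ\chi.
\end{equation}
Only consecutive translates of the initial strip overlap, and the definitions agree there. At most $Ce^b$ steps are needed to cover $|\vartheta|<4\pi$, and each changes $\chi-\id$ by at most $Ce^{-Ab}e^\sigma$. We obtain $\chi$ on $X(\Omega'-\rho\un,]-4\pi,4\pi[)$, with
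\[
\|\chi-\id\|\le e^{-(2d+9)b}e^{\sigma/2}.
\]
The map $G:=\chi^{-1}\circ\Delta\circ\chi$ is defined on $X(\Omega'-4\rho\un,]-\pi,\pi[)$, where $\|G-\Delta\|\le Ce^{-(2d+9)b}e^{\sigma/2}$. It commutes with $T$, by \eqref{chi} and because $\widetilde F$ commutes with $\Delta$.

\smallskip

\textsl{Second step: moving $G$ to the large domain.} On $W:=X(\Omega-4\rho\un,]-1,1[)$ we have $\operatorname{Re}y>0$, hence $|1+y|>\max(1,|y|)$. So $K$ decreases every coordinate of $x$, and sends $W$ into $\{|y|<1,\ |\vartheta|<1\}$. This is the key point: although $W$ crosses the whole of $\Omega-4\rho\un$, its image lies in the domain of $G$.

On $K(W)$ we have $|1-y|\ge e^{-b/2}/C$. Thus the derivative of $K^{-1}$ is bounded by $Ce^{b/2}$ within distance $\rho$ of $K(W)$. It follows that $\widehat G:=K^{-1}\circ G\circ K$ is defined on $W$, with
\[
\|\widehat G-\Delta\|\le e^{-(2d+8)b}e^{\sigma/2}.
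\]
By \eqref{model} and the injectivity of $K$, it commutes with $F_0$ wherever both compositions are defined. Apply the Straightening Lemma to $\widehat G$, with $a=2\pi$, $\delta=1$ and $s=1/2$. We get $\psi$ on $X(\Omega-5\rho\un,]-1/2,2\pi+1/2[)$ such that
\[
\|\psi-\id\|\le e^{-5b}e^{\sigma/4},\qquad\psi\circ\Delta=\widehat G\circ\psi\quad\text{for }|\vartheta|<1/2.
\]

\smallskip

\textsl{Third step: descent.} The map $F_0$ moves $x$ and $\vartheta$ by at most $Ce^{-b/2}$, which is much less than $r$. Hence $F:=\psi^{-1}\circ F_0\circ\psi$ is defined on $W':=X(\Omega-r\un,]-1/4,2\pi+1/4[)$. For $|\vartheta|<1/4$ we have
\[
\psi F\Delta=F_0\widehat G\psi=\widehat GF_0\psi=\psi\Delta F,
\]
so $F$ commutes with $\Delta$. Therefore $p:=F-T$ descends to $\cD(\Omega-r\un)\cap(\CC^*)^d$. It is bounded by $Ce^{-b/2}$, and tends to zero on the coordinate hyperplanes because all $k_j$ are positive. By Riemann's extension theorem and \eqref{schwarz}, we have $F\in\cF(\Omega-r\un,e^{-b/3})$.

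On $W'\cap\{|y|<e^{-b/6}\}$, the map $K\circ\psi$ moves $x$ and $\vartheta$ by much less than $r$. So $\Psi:=\chi\circ K\circ\psi$ is defined there. For $|\vartheta|<1/4$ we have
\[
\Psi\Delta=\chi K\widehat G\psi=\chi GK\psi=\Delta\Psi.
\]
Thus $g:=\Psi-\id$ descends as well. It is bounded by $1/2$ and extends by zero to the hyperplanes. Finally, \eqref{model} and \eqref{chi} give $\Psi F=\chi KF_0\psi=\chi TK\psi=\widetilde F\Psi$ near the origin.
\end{proof}

\section{Necessity of the arithmetical condition}\label{sec:nec}

Proposition \ref{glue} transfers a uniform bound on the conjugacies from one region to the next. The existence of an initial uniform bound rests on polynomial dependence on the germ, an argument familiar from \cite{PM01}.

\subsection{Lacunary sequences of near-resonances}

\begin{theorem}\label{necessary}
Let $\lambda$ be weakly linearising, with all $|\lambda_j|=1$. Let $k_1,k_2,\ldots\in\Gamma_+$ be such that the numbers $b_i:=b(k_i)$ satisfy $b_{i+1}\ge2b_i>0$. Then the sequence $(k_i,b_i)$ is summable.
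\end{theorem}

\begin{proof}
The terms with $|k_i|>b_i^2$ form a summable subsequence, by Lemma \ref{basic}(1). By Lemma \ref{basic}(3), we may therefore assume that $|k_i|\le b_i^2$, that $b_{i+1}\ge12Ab_i$, that $b_1$ is large, and that all $k_i$ have the same support $J$. The regions are then products of regions in $\RR^J$ with a fixed orthant. A germ on $\CC^J$ can be extended linearly in the other variables, so $(\lambda_j)_{j\in J}$ is weakly linearising. Hence we may assume that $J=\{1,\ldots,d\}$. Put
\[
\Omega_i:=\Omega_{i-1}[k_i,b_i/2],\qquad r_i:=e^{-b_i/7},\qquad\varrho_i:=\sum_{l>i}r_l\le1,\qquad\Omega_i^*:=\Omega_i-\varrho_i\un.
\]
Put also $\eta_0:=1$ and $\eta_i:=e^{-Ab_i}$, and let $\mathbb D_R$ be the open polydisc of radius $e^{-R}$.

For $F=\Lambda ze^p$, the solution of \eqref{conj} has the form $ze^{u_F}$, where $u_F(0)=0$ and
\[
u_F(\Lambda z)-u_F(z)=p\big(ze^{u_F(z)}\big).
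\]
The coefficient $u_\alpha$ of $z^\alpha$ in $u_F$ is a continuous polynomial in $p$, of degree at most $|\alpha|$, which vanishes at $p=0$. We shall find $R_0$ such that the following holds for all $i$, with $R_i:=R_{i-1}+r_i$.

\smallskip

\noindent(P$_i$) \textsl{We have $-R_i\un\in\Omega_i^*$. For every $F\in\cF(\Omega_i^*,\eta_i)$, the series $u_F$ converges on $\mathbb D_{R_i}$ and is bounded there by $1$.}

\smallskip

\noindent This gives $-(R_0+1)\un\in\Omega_i$ for all $i$, and the theorem follows from Lemma \ref{basic}(2).

Consider the Banach space of holomorphic maps $p$ on $\cD(\Omega_0^*)$, with norm $\sup\|p\|/|z_1\cdots z_d|$. By hypothesis, it is the union of the closed sets $\{p:\ \|u_\alpha\|\le L^{|\alpha|}\text{ for all }\alpha\}$, $L\in\NN$. By Baire's theorem one of them contains a ball. A polynomial of degree $n$ in one variable, bounded by $1$ on the unit disc, is bounded by $|s|^n$ at any point $s$ outside it. Applying this on complex lines through the centre of the ball, we obtain $\|u_\alpha\|\le L'^{|\alpha|}$ on the unit ball, for some $L'$. So (P$_0$) holds for $R_0$ large.

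Assume (P$_{i-1}$), and write $k=k_i$, $b=b_i$, $r=r_i$. The region $\Omega:=\Omega_{i-1}-\varrho_i\un$ satisfies \eqref{standing} by Lemma \ref{basic}(4). We have $\Omega-r\un=\Omega_{i-1}^*$ and $\Omega'=\Omega_i^*$. Since $\eta_{i-1}\ge e^{-b/12}$, the Schwarz lemma applied in the variable $s$ to the family $\Lambda ze^{sp}$ shows that
\begin{equation}\label{small}
\|u_F\|\le e^{-b/4}\ \text{ on }\mathbb D_{R_{i-1}}\qquad\text{for all }F\in\cF(\Omega_{i-1}^*,e^{-b/3}).
\end{equation}
Apply this first to $F_0$. By \eqref{model}, $u_{F_0}=-\log(1-y)\un/|k|$. Hence
\[
|y|\le2|k|e^{-b/4}\le e^{-b/5}\qquad\text{on }\mathbb D_{R_{i-1}}.
\]
In particular $-R_{i-1}\un$ lies in $\Omega'=\Omega_i^*$, and so does $-R_i\un$. Moreover, $\mathbb D_{R_{i-1}}$ is contained in $\cD(\Omega-r\un)\cap\{|y|<e^{-b/6}\}$.

Now let $\widetilde F\in\cF(\Omega_i^*,\eta_i)$, and take $F$ and $\Psi=ze^g$ from Proposition \ref{glue}. By \eqref{small}, the map $H=ze^{u_F}$ sends $\mathbb D_{R_i}$ into $\mathbb D_{R_{i-1}}$, where $\Psi$ is defined. The composite $\Psi\circ H$ is tangent to the identity and conjugates $\Lambda$ to $\widetilde F$. Thus $u_{\widetilde F}=u_F+g\circ H$ is holomorphic on $\mathbb D_{R_i}$ and bounded by $1$. This proves (P$_i$).
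\end{proof}

\subsection{An exact criterion}

We say that $\lambda$ has \textsl{rank one} if, for all large $n$, the set $E_n$ lies on a line through the origin.

\begin{theorem}\label{criterion}
Let $\lambda$ have rank one, with all $|\lambda_j|=1$. Then $\lambda$ is weakly linearising if and only if \eqref{C} holds. If in addition \eqref{Bm} holds, then $\lambda$ is linearising if and only if \eqref{C} holds.
\end{theorem}

\begin{proof}
In view of Theorem \ref{sufficient}, it remains to derive \eqref{C} when $\lambda$ is weakly linearising. For large $n$ with $E_n\ne\emptyset$, let $\ell_n$ be the shortest element of $E_n$. By \eqref{rules}, truncating by $E_n$ amounts to truncating by $\ell_n$.

Suppose $\ell_n=k$ and $n<n'\le\log_2b(k)$. Then $k\in E_{n'}$, so $|\ell_{n'}|\le|k|\le4^n$. Hence $\ell_{n'}\in E_n$, and $\ell_{n'}=k$. The indices $n$ with $\ell_n=k$ therefore form an interval ending at $\lfloor\log_2b(k)\rfloor$. By \eqref{rules}, the corresponding truncations merge into a single one, of depth at most $2b(k)$.

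List the distinct vectors $\ell_n$ in order as $k_1,k_2,\ldots$ The integers $\lfloor\log_2b(k_i)\rfloor$ increase strictly. So Theorem \ref{necessary} applies to the terms of even index and to those of odd index, and Lemma \ref{basic} gives \eqref{C}.
\end{proof}

\begin{remark}\rm
For $d=1$ this is the theorem of Bruno and Yoccoz. For $d\ge2$, the rank is one as soon as $(\lambda_1,\ldots,\lambda_{d-1})$ is Diophantine, whatever $\lambda_d$ is on the unit circle. Indeed, let $n$ be large and $k,k'\in E_n$. The Diophantine bound forces $k_d\neq0$. The vector $m=k'_dk-k_dk'$ has last entry zero and entries bounded by $16^n$, and $|\lambda^m-1|\le2\cdot4^ne^{-2^n}$. Hence $m=0$.
\end{remark}

\begin{remark}\label{gaps}\rm
Three questions are not settled here. First, we do not know whether \eqref{C} is necessary without the rank one hypothesis. Proposition \ref{glue} needs $\widetilde F-\Lambda$ to be much smaller than the divisor at hand, so it cannot be iterated within one scale. Second, we do not prove that \eqref{Bm} is necessary. Third, Theorem \ref{necessary} uses $|\lambda_j|=1$, whereas Theorem \ref{sufficient} does not.
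\end{remark}

\section*{Appendix: Proof of the Straightening Lemma}

We use the following form of H\"ormander's theorem, see \cite[Chapter VIII, \S6]{D}. Let $Y$ be a Stein manifold of dimension $d$ with a flat K\"ahler metric. Let $\varphi$ be a smooth real function whose complex Hessian is bounded below by a positive continuous function $\gamma$. For any smooth $\bar\partial$-closed $(0,1)$-form $\mu$ such that the right-hand side below is finite, there is $v$ with $\bar\partial v=\mu$ and
\[
\int_Y|v|^2e^{-\varphi}\le C\int_Y\gamma^{-1}|\mu|^2e^{-\varphi}.
\]
As before, constants $C$ depend only on $d$.

The argument is insensitive to the sign and the origin of $\vartheta$. For $0\le r\le\rho$ put $\delta_r=\delta-|k|r\ge\delta/2$, and
\[
U_r:=X(\Omega-r\un,]-\delta_r,\delta_r[),\qquad V_r:=X(\Omega-r\un,]-\delta_r,a+\delta_r[).
\]
The sets $U_r$ and $U_r+t$ are disjoint and contained in $V_r$. A polydisc of radius $\varrho$ centred in $U_{r+\varrho}$ lies in $U_r$, and similarly for $V$. On such a polydisc, $e^\sigma$ varies by a bounded factor.

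\medskip

\noindent\textsl{The linear equation.} Let $p$ be holomorphic on $U_r$, with $\|p\|\le\eta e^{s\sigma}$, and let $r+\varrho\le\rho$. We construct a holomorphic $g$ on $V_r$ such that
\begin{equation}\label{linear}
g(\zeta+t)-g(\zeta)=p(\zeta)\ \text{ on }U_r,\qquad\|g\|\le C\varrho^{-d-1}\eta e^{s\sigma/2}\ \text{ on }V_{r+\varrho}.
\end{equation}
Choose a smooth function $\xi$ of $\vartheta$ with values in $[0,1]$, equal to $1$ for $\vartheta\le-\delta/4$ and to $0$ for $\vartheta\ge\delta/4$, with $|\xi'|\le3/\delta$. For $\zeta\in U_r$ set
\[
g_0(\zeta)=-\xi p(\zeta),\qquad g_0(\zeta+t)=(1-\xi)p(\zeta),
\]
and let $g_0$ vanish on the rest of $V_r$. This smooth map solves the difference equation. So $\bar\partial g_0$ descends to a closed form $\mu$ on $Y:=X(\Omega-r\un,\RR)/\ZZ t$, and $|\mu|\le C\rho^{-1}\eta e^{s\sigma}$.

Each component of $Y$ is a tube over an open convex set, divided by a full lattice of imaginary translations. It is therefore Stein and flat. The fibre of $Y$ above a point $x$ has volume $(2\pi)^{d-1}a\le(2\pi)^d$. Take $\varphi=s\sigma+\sum_je^{sx_j/2}$. Since all $x_j\le0$, its complex Hessian is at least $s^2e^{s\sigma/2}/16$. H\"ormander's theorem, applied componentwise, provides $v$ with $\bar\partial v=\mu$ and
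\[
\int_Y|v|^2e^{-s\sigma}\le C\rho^{-2}\eta^2\int_{]-\infty,0]^d}e^{s\sigma/2}\,dx\le C\rho^{-2}\eta^2.
\]
Then $g=g_0-v$ is holomorphic on $V_r$ and solves the difference equation. A polydisc of radius $\varrho$ in $V_r$ embeds in $Y$, because $\varrho\le1$ and $2|k|\varrho<a$. The mean value inequality on this polydisc gives the bound in \eqref{linear}.

\medskip

\noindent\textsl{The quadratic step.} Write $P(\zeta)=\zeta+t+p(\zeta)$ and $\chi=\id+g$. Suppose that $r+3\varrho\le\rho$ and that $\varrho^{-d-2}\eta$ is small enough. Then $\|g\|\le\varrho/100$ on $V_{r+\varrho}$, and $g$ has derivative at most $1/2$ on $V_{r+2\varrho}$. On $U_{r+3\varrho}$, the Cauchy estimates show that $e(\zeta):=p(\zeta+g(\zeta))-p(\zeta)$ satisfies $\|e\|\le C\varrho^{-d-2}\eta^2e^{s\sigma}$. By the contraction principle, the equation
\[
p'=e(\zeta)+g(\zeta+t)-g(\zeta+t+p')
\]
has a holomorphic solution $p'(\zeta)$ on $U_{r+3\varrho}$, with $\|p'\|\le2\|e\|$. By \eqref{linear}, this equation says that $P\circ\chi=\chi\circ P'$, where $P'(\zeta)=\zeta+t+p'(\zeta)$.

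\medskip

\noindent\textsl{The iteration.} Start from $r=0$ and repeat the quadratic step with $\varrho_m=2^{-m}\rho/8$, $m\ge0$. The total loss is $3\sum_m\varrho_m=3\rho/4$. We obtain maps $P_m$ and $\chi_m=\id+g_m$, with bounds $\eta_0=\eta$ and $\eta_{m+1}=C\varrho_m^{-d-2}\eta_m^2$. If the constant $c$ of the lemma is small enough, then by induction $\eta_m\le2^{-(d+3)m}\eta$, and the smallness assumption holds at every step. Consequently, on $V_{3\rho/4}$,
\[
\|g_m\|\le C4^{-m}\rho^{-d-1}\eta e^{s\sigma/2},\qquad\|Dg_m\|\le Cc\,2^{-m}.
\]
The total displacement is less than $\rho/8$, and the product of the numbers $1+\sup\|Dg_m\|$ converges. Hence the composites $\chi_0\circ\cdots\circ\chi_m$ are defined on $V_\rho$ and converge uniformly there. Their limit $\chi$ satisfies the required bound. On $U_\rho$ we have
\[
P\circ\chi_0\circ\cdots\circ\chi_m=\chi_0\circ\cdots\circ\chi_m\circ P_{m+1},
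\]
and $P_{m+1}$ tends to the translation by $t$. Passing to the limit gives the functional equation. As $\delta_\rho\ge\delta/2$, the lemma is proved.\qed

\end{document}
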